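\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemS}{Lemma}[section]
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Hur}{\mathrm{Hur}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\coker}{coker}

\title{Fixed loci of finite groups and\\ wild ramification of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
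\maketitle
{\def\thefootnote{}\footnotetext{\textbf{Keywords}: Hurwitz space, fixed point scheme, higher ramification groups, nearby cycles, obstruction, shuffle algebra.}}

\noindent\textbf{Abstract}: We bound the wild ramification in the $\ell$-adic cohomology of Hurwitz spaces. Let $G$ be any finite group whose Sylow $p$-subgroups have order $p^n>1$. The upper ramification groups at $p$ of index greater than $n-1+1/(p-1)$ act trivially on the cohomology of the moduli space of $G$-covers, for every genus and every number of branch points. This follows from an optimal bound for the fixed locus of a finite group acting on a smooth proper scheme or stack over a $p$-adic ring. The main step turns approximate fixed points into exact ones.

\section{Introduction}

Let $G$ be a finite group, and let $h,r\geq0$ be integers with $2h-2+r>0$. The Hurwitz space $\Hur_{G,h,r}$ classifies the connected $G$-covers of curves of genus $h$ that are unramified outside $r$ marked points. It is defined over $\Q$. At primes not dividing $|G|$ it has good reduction and its cohomology is unramified (\cite{Fu}, \cite{ACV}). We consider the remaining primes. The problem is to bound the ramification at $p$ in terms of the order $p^n$ of a Sylow $p$-subgroup of $G$.

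So far this problem has mostly been studied for $(h,r)=(0,3)$. The Hurwitz space is then finite, and its residue fields are the fields of moduli of three-point covers. These fields are unramified at $p$ if $n=0$, by Beckmann \cite{Be}. They are tamely ramified if $n=1$, by Wewers \cite{We}, who built on work of Raynaud \cite{Ra}. Obus proved that their $n$-th upper ramification groups vanish when the Sylow subgroups are cyclic and $G$ is $p$-solvable \cite{Ob1}. He also treated cyclic Sylow subgroups on which the normalizer acts through an involution, under a condition on the branching indices \cite{Ob2}. In dimension one, Bouw and Wewers \cite{BW} described the reduction of certain spaces of four-point covers with $n=1$. All these works analyse the stable reduction of the covers, and this is the source of their hypotheses on $G$. To our knowledge, the literature contains no bound in terms of $n$ for general $G$, or for the higher cohomology of general Hurwitz spaces.

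We give such a bound for all $G$, $h$ and $r$ (Theorem \ref{hurwitz}). If $n\geq1$ and $\ell\neq p$, the upper ramification groups at $p$ of index
\[ u>n-1+\frac1{p-1} \]
act trivially on every $H^i(\Hur_{G,h,r}\otimes\overline\Q,\Q_\ell)$. The bound is independent of $h$, $r$ and $i$, and cyclic covers show that it cannot be lowered by more than $1/(p-1)$.

The proof uses only that a Hurwitz space is a fixed locus of $G$ in a moduli stack of curves, which is smooth over $\Z$. We establish the bound for fixed loci in any smooth proper Deligne--Mumford stack over a $p$-adic ring (Theorem \ref{main}). In that generality it is optimal. It is the bound that Fontaine obtained for commutative finite flat group schemes \cite{Fo}, and his theorem on the torsion of abelian schemes is a special case.

The central step concerns approximate fixed points (Theorem \ref{fixed}). On a smooth scheme, a point that is fixed by $G$ modulo $p^j$, with $j>n+1/(p-1)$, is congruent modulo $p^{j-n}$ to a true fixed point. The obstructions to improving an approximate fixed point lie in the cohomology of $G$. We make them vanish by deforming over a shuffle algebra, whose pieces of positive degree are free $G$-modules, and we then specialize by an invariant character. This yields a retraction onto the fixed locus from one of its tubular neighbourhoods.

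The link between approximate solutions and ramification is Fontaine's property $(P_m)$ \cite{Fo}. Its formulation by tubular neighbourhoods is due to Abbes and Saito \cite{AS}, and Hattori applied it to group schemes \cite{Ha}. These works concern finite schemes. We pass to higher dimension by means of de Jong's alterations. In equal characteristic, bounds for the ramification of nearby cycles were obtained by other methods by Hu and Teyssier (\cite{HT}, \cite{Hu}).

\section{Tubular neighbourhoods and nearby cycles}\label{prelim}

Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $\OO$, uniformizer $\pi$, and algebraically closed residue field $k$ of characteristic $p>0$. Let $\CC$ be the completion of $\overline K$, and normalize its valuation by $v(\pi)=1$. Put $e=v(p)$ and
\[ c=v(|G|)+\frac e{p-1}. \]
We write $\Gamma^u$ for the ramification groups of $\Gamma=\Gal(\overline K/K)$ in the upper numbering of \cite[IV]{Se}. For $u>0$ they are pro-$p$ groups. We fix a prime $\ell\neq p$, and $\Lambda$ denotes one of the rings $\Z/\ell^m$.

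If $G$ acts on an affine $\OO$-scheme $U=\Spec A$, the \emph{fixed scheme} $U^G$ is defined by the ideal generated by the $gf-f$, for $g\in G$ and $f\in A$. Thus $U^G(R)=U(R)^G$ for every $\OO$-algebra $R$. When $U$ is smooth, the generic fibre of $U^G$ is smooth, but $U^G$ need not be flat.

For a separated $\OO$-scheme $P$ of finite type, let $P^{\rig}$ be the rigid generic fibre of its $\pi$-adic completion. Specialization gives a morphism $\lambda$ from the \'etale site of $P^{\rig}_\CC$ to that of $P_k$. By \cite[Cor.~5.3]{Ber} or \cite[Thm.~3.5.13]{Hub}, it computes the nearby cycles:
\begin{equation}\label{comp}
R\Psi_P\Lambda\cong R\lambda_*\Lambda,\qquad
H^i(P_k,R\Psi_P\Lambda)\cong H^i(P^{\rig}_\CC,\Lambda).
\end{equation}
These isomorphisms are functorial and $\Gamma$-equivariant.

Let $Y\subset P$ be a closed subscheme and $j>0$ a rational number. The \emph{tubular neighbourhood} $T^j(Y,P)\subset P^{\rig}$ is defined locally by the inequalities $v(f)\geq j$, where $f$ runs through generators of the ideal of $Y$. It is a quasi-compact open subspace, defined over $K$, and it contains $Y^{\rig}$. A morphism $P'\to P$ that maps a closed subscheme $Y'$ into $Y$ maps $T^j(Y',P')$ into $T^j(Y,P)$.

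The relation with ramification is the following classical fact.

\begin{lemS}\label{discs}
Let $L/K$ be finite, let $f$ be the minimal polynomial of a uniformizer $z_0$ of $L$, and let $j>1$ be rational. Over $\CC$, the locus $v(f(z))\geq j$ is a finite disjoint union of discs $v(z-z_1)\geq\rho$, where $z_1$ is a root of $f$ and $\rho>v(z_1)$ is rational. Each of these discs is stable under $\Gamma^{j-1}$.
\end{lemS}

\begin{proof}
Put $d=[L:K]$ and
\[ \phi(t)=\sum_{f(z')=0}\min\bigl(t,v(z_0-z')\bigr). \]
This function is strictly increasing, and it is unchanged if $z_0$ is replaced by a conjugate. If $z_1$ is a root closest to $z$, then $v(f(z))=\phi(v(z-z_1))$. The locus is therefore the union of the discs centred at the roots with $\rho=\phi^{-1}(j)$. All roots have valuation $1/d$, so $\phi(1/d)=1$ and $\rho>1/d$.

Suppose that $L/K$ is Galois, with Herbrand function $\varphi_{L/K}$. Then $\phi(t)=1+\varphi_{L/K}(dt-1)$ by \cite[IV, \S3, Lemma 3]{Se}. Hence $v(\sigma z_1-z_1)\geq\rho$ for every root $z_1$ and every $\sigma\in\Gamma^{j-1}$.

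In general, let $\tilde z$ be a uniformizer of the Galois closure, with minimal polynomial $\tilde f$. Write $z_1=Q(\tilde z)$ with $Q\in\OO[z]$. Then $\tilde f$ divides $f\circ Q$ in $\OO[z]$. So $Q$ maps the disc of $\tilde f$ that contains $\tilde z$ and $\sigma\tilde z$ into the locus $v(f)\geq j$. By connectedness, $z_1$ and $\sigma z_1$ lie in the same disc.
\end{proof}

Conversely, two roots in the same disc are conjugate under $\Gamma^{j-1}$ (\cite[Thm.~3.3, Prop.~3.7]{AS}). We need this only in Example \ref{sharp}.

\section{Approximate fixed points}

This section constructs a retraction of $T^j(U^G,U)$ onto $(U^G)^{\rig}$ when $U$ is smooth and $j>c$.

\subsection{Reminder on the shuffle algebra}

Let $S_i$ be the free abelian group on the words $[g_1|\cdots|g_i]$ of length $i$ in the alphabet $G$. The shuffle product of two words of lengths $i$ and $i'$ is the sum, with multiplicities, of the $\binom{i+i'}{i}$ words obtained by interleaving them. It makes $S=\bigoplus_{i\geq0}S_i$ a commutative graded ring with $S_0=\Z$ (\cite[\S1.4]{Re}).

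The group $G$ acts on this ring by left translation of the letters. It permutes the words of a given positive length freely, so $S_i$ \emph{is a free $\Z[G]$-module for $i\geq1$}. The element $s=\sum_{g}[g]\in S_1$ is invariant.

Fix $a\in\OO$ with $a\neq0$. For a flat $\OO$-algebra $R$ and $i\geq1$, put
\[ E_i(R)=(R\otimes S)\big/\bigl(s-a,\ R\otimes S_{\geq i}\bigr). \]
This is an $R$-algebra with an $R$-linear action of $G$, and $E_1(R)=R/aR$.

\begin{lem}\label{graded}
The kernel of $E_{i+1}(R)\to E_i(R)$ is $(R/aR)\otimes S_i$. It has square zero, and $E_{i+1}(R)$ acts on it through $E_1(R)$.
\end{lem}

\begin{proof}
The kernel is the image of $R\otimes S_i$. It is killed by $S_{\geq1}$, which gives the last two assertions. It is also killed by $a$, since $a=s$ in $E_{i+1}(R)$.

Conversely, let $x\in R\otimes S_i$ be congruent to $(s-a)y$ modulo $R\otimes S_{\geq i+1}$, and let $y_0,y_1,\dots$ be the homogeneous components of $y$. Then
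\[ ay_0=0,\qquad ay_l=sy_{l-1}\quad(0<l<i),\qquad x=sy_{i-1}-ay_i. \]
As $a$ is not a zero divisor in $R\otimes S$, we get $y_0=\dots=y_{i-1}=0$ and $x=-ay_i$.
\end{proof}

Assume now that $v(a)>c$, and put $b=a/|G|$. For $l\geq1$ we have $v(l!)\leq(l-1)e/(p-1)$, and so
\[ v(b^l/l!)\geq v(b)+(l-1)(v(a)-c). \]
Hence the elements $b^l/l!$ with $l\geq i$ generate a nonzero ideal $\mathfrak b_i$ of $\OO$. We have $\mathfrak b_1=b\OO$, and the $\mathfrak b_i$ define the $\pi$-adic topology.

\begin{lem}\label{character}
Sending each word of length $l$ to $b^l/l!$ defines a compatible system of $G$-invariant $R$-algebra homomorphisms
\[ \chi_i:E_i(R)\longrightarrow R/\mathfrak b_iR, \]
functorial in $R$.
\end{lem}

\begin{proof}
The resulting $R$-linear map $R\otimes S\to R$ is invariant. It is multiplicative because
\[ \binom{l+l'}{l}\frac{b^{l+l'}}{(l+l')!}=\frac{b^l}{l!}\cdot\frac{b^{l'}}{l'!}. \]
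It sends $s$ to $|G|b=a$, and $R\otimes S_{\geq i}$ into $\mathfrak b_iR$.
\end{proof}

\subsection{Vanishing of the obstructions}

\begin{thm}\label{fixed}
Let $G$ act on a smooth affine $\OO$-scheme $U$, and let $a\in\OO$ be nonzero with $v(a)>c$. Let $R\to R'$ be a surjection of flat, $\pi$-adically complete $\OO$-algebras. Let $y\in U(R)$ be a point whose images in $U(R/aR)$ and in $U(R')$ are fixed by $G$. Then there is a point $y'\in U(R)^G$ that is congruent to $y$ modulo $a/|G|$ and has the same image as $y$ in $U(R')$.
\end{thm}

The case $R'=0$ is allowed.

\begin{proof}
Write $U=\Spec A$. If $B$ is an $\OO$-algebra with an action of $G$, call a point of $U(B)$ \emph{equivariant} when the homomorphism $A\to B$ commutes with $G$. If $G$ acts trivially on $B$, this means that the point is fixed.

Let $\bar y_i$ be the image of $y$ under $R\to R'\to E_i(R')$. It is equivariant by hypothesis. We construct compatible equivariant points $y_i\in U(E_i(R))$ that lift the $\bar y_i$, starting from $y_1=y\bmod a$.

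Suppose that $y_i$ has been constructed. By Lemma \ref{graded}, applied to $R$ and to $R'$, the homomorphism
\[ E_{i+1}(R)\longrightarrow B=E_i(R)\times_{E_i(R')}E_{i+1}(R') \]
is surjective. Its kernel is the square-zero ideal $J\otimes S_i$, where $J=\ker(R/aR\to R'/aR')$. The pair $(y_i,\bar y_{i+1})$ is an equivariant point of $U(B)$. Since $U$ is smooth, it lifts to $E_{i+1}(R)$, and its lifts form a torsor under
\[ \Theta=\Der_\OO(A,J\otimes S_i)=\Der_\OO(A,J)\otimes S_i, \]
where $A$ acts on $J$ through $y_1$.

The group $G$ acts on this torsor by $\psi\mapsto g\psi g^{-1}$, compatibly with its diagonal action on $\Theta$. The obstruction to an equivariant lift therefore lies in $H^1(G,\Theta)$. As $S_i$ is free over $\Z[G]$, the module $\Theta$ is induced from the trivial subgroup, and $H^1(G,\Theta)=0$. This gives $y_{i+1}$.

By Lemma \ref{character}, the points $\chi_i(y_i)\in U(R/\mathfrak b_iR)$ are compatible and fixed by $G$. Let $y'\in U(R)^G$ be their limit. The case $i=1$ shows that $y'\equiv y$ modulo $b$. Because $\chi_i$ is a homomorphism of $R'$-algebras on $E_i(R')$, the point $\chi_i(\bar y_i)$ is the image of $y$ in $U(R'/\mathfrak b_iR')$. So $y'$ and $y$ agree in $U(R')$.
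\end{proof}

\subsection{Construction of the retraction}

The condition $v(a)>v(|G|)+v(p)/(p-1)$ does not depend on the normalization of $v$. We may therefore apply Theorem \ref{fixed} over any finite extension of $K$, with the same $v$ and $c$.

\begin{cor}\label{retraction}
Let $G$ act on a smooth affine $\OO$-scheme $U$, and let $j>c$ be rational. Let $K'/K$ be a finite extension that contains an element $a$ of valuation $j$. Then the inclusion $(U^G)^{\rig}\subset T^j(U^G,U)$ has a retraction defined over $K'$.
\end{cor}

\begin{proof}
Write $U=\Spec A$, and let $f_1,\dots,f_q$ generate the ideal $I$ of $U^G$. Let $\mathcal A$ be the affinoid algebra of $T^j(U^G,U)_{K'}$. It is obtained by inverting $\pi$ in the $\pi$-adic completion of
\[ (A\otimes\OO_{K'})[t_1,\dots,t_q]/(at_1-f_1,\dots,at_q-f_q). \]
Let $R$ be the image of this completion in $\mathcal A$. The quotient $\mathcal A/I\mathcal A$ is the algebra of $(U^G)^{\rig}_{K'}$; let $R'$ be the image of $R$ in it. The rings $R$ and $R'$ are flat, noetherian and $\pi$-adically complete.

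The tautological point $A\to R$ kills $I$ modulo $a$, and also in $R'$. Theorem \ref{fixed} gives a homomorphism $A/I\to R$ whose composite with $R\to R'$ is the natural map. Its generic fibre is the required retraction.
\end{proof}

\section{Ramification of fixed loci}

In this section $p$ divides $|G|$, so that $c>1$. We fix a rational number $j>c$ whose denominator is prime to $p$, and we put $\Pi=\Gamma^{j-1}$. In Corollary \ref{retraction} we can then take $K'/K$ tame, which makes the retraction $\Pi$-equivariant. We first study the action of $\Pi$ on the tubular neighbourhood of a semistable scheme, and then transfer the result to fixed loci.

\subsection{The semistable case}

Let $L/K$ be finite, with uniformizer $z_0$. Let $Y$ be a strictly semistable $\OO_L$-scheme in the sense of \cite[2.16]{dJ}. Its generic fibre is smooth. Each closed point $y$ of its special fibre has an open neighbourhood that is \'etale over
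\begin{equation}\label{model}
\Spec\OO_L[x_1,\dots,x_q]/(x_1\cdots x_\nu-z_0),\qquad 1\leq\nu\leq q,
\end{equation}
with $y$ mapping to the origin. On such a neighbourhood the nearby cycles are given by
\begin{equation}\label{nearby}
R^1\Psi\Lambda(1)=\coker\Bigl(\Lambda\to\bigoplus_{l=1}^{\nu}\Lambda_{\{x_l=0\}}\Bigr),\qquad
R^i\Psi\Lambda=\textstyle\bigwedge^iR^1\Psi\Lambda .
\end{equation}
Here the $l$-th generator is the Kummer class of $x_l$, and the second identification is the cup product (\cite[I, 3.3]{SGA7}, \cite[\S3]{Il}).

\begin{prop}\label{tube}
Assume $L\neq K$. Let $Y\hookrightarrow P$ be a closed immersion of $\OO$-schemes, with $P$ smooth, separated and of finite type. Then $\Pi$ acts trivially on $H^i(T^j(Y,P)_\CC,\Lambda)$ for all $i$.
\end{prop}

\begin{proof}
Put $T=T^j(Y,P)_\CC$, and let $\lambda$ be the specialization morphism from $T$ to $P_k$. It suffices to show that $\Pi$ acts trivially on the sheaves $R^i\lambda_*\Lambda$. Indeed, the Leray spectral sequence then gives $(\sigma-1)^{i+1}=0$ on $H^i(T,\Lambda)$ for every $\sigma\in\Pi$. So $\sigma^{\ell^N}$ acts trivially for some $N$ independent of $\sigma$, and every element of the pro-$p$ group $\Pi$ is an $\ell^N$-th power.

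The question is now local on $P$, near a closed point $y$ of the special fibre of $Y$. Choose a chart \eqref{model} at $y$, and let $f$ be the minimal polynomial of $z_0$ over $K$. The scheme \eqref{model} equals
\[ \Spec\OO[x_1,\dots,x_q]/\bigl(f(x_1\cdots x_\nu)\bigr). \]
Since $f$ is an Eisenstein polynomial of degree at least $2$, the $x_l$ form a basis of the cotangent space of $Y\otimes_\OO k$ at $y$. Lift them to $P$. Complete them to a basis of the cotangent space of $P_k$ by elements $w_1,\dots,w_t$ of the ideal of $Y$. After shrinking $P$, the map $(x,w):P\to\mathbf A_\OO^{q+t}$ is \'etale.

The subscheme of $P$ with equations
\[ f(x_1\cdots x_\nu)=w_1=\dots=w_t=0 \]
contains $Y$ as a closed subscheme, and both are \'etale over \eqref{model}. After shrinking $P$ again, they are equal. Consequently $T$ is the disjoint union of the spaces
\[ T_D=\{x_1\cdots x_\nu\in D,\ \ v(w_1)\geq j,\dots,v(w_t)\geq j\}, \]
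where $D$ runs through the discs of Lemma \ref{discs}. By that lemma, each $T_D$ is stable under $\Pi$.

Let $D$ be the disc $v(z-z_1)\geq\rho$. Choose a finite extension $F$ of $K(z_1)$ that contains elements $\alpha$ and $\beta$ of valuations $j$ and $\rho$. Then $T_D=\mathcal T^{\rig}_\CC$, where $\mathcal T\subset P_{\OO_F}\times\mathbf A^{t+1}$ is the $\OO_F$-scheme with equations
\[ x_1\cdots x_\nu=z_1+\beta\tau_0,\qquad w_l=\alpha\tau_l\quad(1\leq l\leq t). \]
Its special fibre is $Y_0\times\mathbf A^{t+1}$, where $Y_0\subset P_k$ is the reduced special fibre of $Y$.

Since $\rho>v(z_1)$, the function $\varepsilon=1+\beta\tau_0/z_1$ is invertible near this special fibre. There the functions $x_1/\varepsilon,x_2,\dots,x_q,\tau_0,\dots,\tau_t$ define an \'etale map to
\[ \Spec\OO_F[X_1,\dots,X_q,\tau_0,\dots,\tau_t]/(X_1\cdots X_\nu-z_1). \]
This scheme is the base change of a strictly semistable scheme over $\OO_{K(z_1)}$, so \eqref{nearby} applies to $\mathcal T$. The Kummer class of $\varepsilon$ is locally trivial. Hence $R^i\Psi_{\mathcal T}\Lambda(i)$ is the pull-back of the sheaf $\bigwedge^i\mathcal L$ on $Y_0$, where
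\[ \mathcal L=\coker\Bigl(\Lambda_{Y_0}\to\bigoplus_{l=1}^\nu\Lambda_{Y_0\cap\{x_l=0\}}\Bigr), \]
and the $l$-th generator of $\mathcal L$ corresponds to the Kummer class of $x_l$.

Affine spaces are acyclic. By \eqref{comp}, the summand of $R^i\lambda_*\Lambda(i)$ that corresponds to $T_D$ is therefore $\bigwedge^i\mathcal L$. It is generated by the cup products of Kummer classes of $x_1,\dots,x_\nu$ on $T_D$. These classes are fixed by $\Pi$, because the $x_l$ are defined over $K$ and $T_D$ is stable. Finally, $\Gamma$ acts trivially on $\Lambda(1)$.
\end{proof}

\subsection{Nearby cycles of the fixed scheme}

Alterations introduce denominators, which we handle as follows. For each $m$, let $M_m$ be a finite $\Z/\ell^m$-module, or a constructible sheaf of such modules, with a continuous action of $\Pi$. We call the family $(M_m)$ \emph{almost trivial} if $M_m/M_m^\Pi$ is killed by a positive integer independent of $m$.

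On each $M_m$ the group $\Pi$ acts through a finite $p$-group, so $M_m/M_m^\Pi$ is the direct summand cut out by an idempotent. It follows that almost triviality passes to subobjects, quotients, extensions and cohomology groups. For sheaves on a quasi-compact space it can be checked on an \'etale cover.

\begin{prop}\label{local}
Let $G$ act on a smooth affine $\OO$-scheme $U$, and put $Z=U^G$. For every $i$, the family $R^i\Psi_Z(\Z/\ell^m)$ is almost trivial.
\end{prop}

\begin{proof}
We use de Jong's theorem \cite[Thm.~6.5]{dJ}: an integral, separated, flat scheme of finite type over a complete discrete valuation ring has an alteration that is quasi-projective and strictly semistable over a finite extension of that ring. Apply it over $\OO[\sqrt\pi]$ to the closure of each connected component of $Z\otimes K(\sqrt\pi)$. We obtain a proper morphism
\[ \varphi:Y=\coprod_lY_l\longrightarrow Z, \]
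where $Y_l$ is strictly semistable over the integers of a field $L_l\neq K$. Each $Y_l$ is quasi-projective over $\OO$ and proper over $U$. So it embeds as a closed subscheme of some $P=\mathbf P^M_U$, compatibly with the maps to $U$.

The morphism $\varphi_K$ is a proper, surjective, generically finite map of smooth varieties. Its trace maps give a morphism $R\varphi_{K*}\Lambda\to\Lambda$ whose composite with $\Lambda\to R\varphi_{K*}\Lambda$ is multiplication by an integer $N\geq1$, independent of $m$. By proper base change and \eqref{comp}, $N$ kills the kernel of
\[ \varphi^*:H^i(Z^{\rig}_\CC,\Lambda)\longrightarrow H^i(Y^{\rig}_\CC,\Lambda). \]

Over $\CC$, the retraction of Corollary \ref{retraction} gives a $\Pi$-equivariant factorization of $\varphi$:
\[ Y^{\rig}\longrightarrow\coprod_lT^j(Y_l,P)\longrightarrow T^j(Z,U)\longrightarrow Z^{\rig}. \]
By Proposition \ref{tube}, $\Pi$ acts trivially on the cohomology of the second space. Thus $\varphi^*\circ(\sigma-1)=0$ for $\sigma\in\Pi$, and
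\begin{equation}\label{killed}
N(\sigma-1)\,H^i(Z^{\rig}_\CC,\Lambda)=0 .
\end{equation}

Let $U'\to U$ be a $G$-equivariant \'etale morphism with $U'$ affine. Then $Z'=U'^G$ is \'etale over $Z$, by the uniqueness of infinitesimal lifts. The same argument, applied to $Y\times_ZZ'\subset\mathbf P^M_{U'}$, proves \eqref{killed} for $Z'$ with the same integer $N$.

These schemes $Z'$ are cofinal among the \'etale neighbourhoods of a closed point $x\in Z_k$. Indeed, let $V$ be an affine \'etale neighbourhood of $x$ in $U$, and let $U'$ be the fibre product over $U$ of its translates by $G$. Then $G$ acts on $U'$ with a fixed point above $x$, and $U'^G$ maps to $V\times_UZ$. Passing to the limit, we find that $N(\sigma-1)$ kills the stalk of $R^i\Psi_Z\Lambda$ at every closed point. It therefore kills the sheaf.
\end{proof}

\subsection{An optimal bound}

For a Deligne--Mumford stack $\X$, let $\X^{(G)}$ be the stack of pairs $(x,\theta)$, where $x$ is an object of $\X$ and $\theta:G\to\Aut(x)$ is a homomorphism. If $\X=[U/\Delta]$ with $\Delta$ a finite group, then
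\begin{equation}\label{chart}
\X^{(G)}=\coprod_\theta\,[\,U^{\theta(G)}/\Delta_\theta\,].
\end{equation}
Here $\theta$ runs through the conjugacy classes of homomorphisms $G\to\Delta$, and $\Delta_\theta$ is the centralizer of $\theta(G)$.

\begin{thm}\label{main}
Let $\X$ be the complement of a relative normal crossings divisor, possibly empty, in a smooth proper Deligne--Mumford stack $\overline\X$ over $\OO$. Let $G$ be a finite group of order divisible by $p$, and let $M$ be the coarse moduli space of $\X^{(G)}$. If
\[ u>v(|G|)+\frac e{p-1}-1, \]
then $\Gamma^u$ acts trivially on $H^i_c(M_{\overline K},\Q_\ell)$ and on $H^i(M_{\overline K},\Q_\ell)$ for all $i$.
\end{thm}

\begin{proof}
Choose $j$ as above with $c<j\leq u+1$, so that $\Gamma^u\subset\Pi$. The stack $\overline\X{}^{(G)}$ is closed in a fibre power of the inertia stack, so it is finite over $\overline\X$. Its coarse space $\overline M$ is thus proper over $\OO$. Let $\iota:M\to\overline M$ be the open immersion. We show that the sheaves $R^i\Psi(\iota_!\Z/\ell^m)$ form an almost trivial family.

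\'Etale locally on its coarse space, $\overline\X$ has the form $[U/\Delta]$, with $U$ smooth affine and $\Delta$ the stabilizer of a given point (\cite[Lemma 2.2.3]{AV}). After refining the cover, we may assume that the boundary $D\subset U$ has strict normal crossings relative to $\OO$. By \eqref{chart}, $\overline M$ is then locally of the form $Z/\Delta_\theta$, where $Z=U^G$ and $G$ acts through $\theta$.

The quotient map $q:Z\to Z/\Delta_\theta$ is finite. For any sheaf $\mathcal F$ on $Z/\Delta_\theta$, summation over $\Delta_\theta$ gives a map $q_*q^*\mathcal F\to\mathcal F$ whose composite with $\mathcal F\to q_*q^*\mathcal F$ is multiplication by $|\Delta_\theta|$. It therefore suffices to treat the extension by zero $\iota'_!\Lambda$ of the constant sheaf on $Z\setminus D$.

For each $G$-orbit $\omega$ of irreducible components of $D$, let $U_\omega$ be the intersection of the components in $\omega$. The $U_\omega$ and their mutual intersections are smooth, affine and $G$-stable. A geometric point of $Z$ that lies on one component of $D$ lies on all its translates. So $Z\cap D$ is the union of the $U_\omega^G$, and there is a finite exact sequence
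\[ 0\to\iota'_!\Lambda\to\Lambda_{U^G}\to\bigoplus_\omega\Lambda_{U_\omega^G}\to\bigoplus_{\omega<\omega'}\Lambda_{(U_\omega\cap U_{\omega'})^G}\to\cdots . \]
Proposition \ref{local} applies to every term after the first, which proves the claim.

Proper base change gives $H^i_c(M_{\overline K},\Lambda)=H^i(\overline M_k,R\Psi(\iota_!\Lambda))$, so these groups form an almost trivial family. Taking the limit over $m$ and inverting $\ell$ gives the assertion for $H^i_c$. As $M_K$ has only finite quotient singularities, the assertion for $H^i$ follows by Poincar\'e duality.
\end{proof}

\begin{cor}\label{scheme}
Let $G$ act on a smooth proper $\OO$-scheme $X$. For $u>c-1$, the group $\Gamma^u$ acts trivially on $H^i(X^G_{\overline K},\Q_\ell)$ for all $i$.
\end{cor}

\begin{proof}
Take $\X=[X/G]$. The term $\theta=\mathrm{id}$ of \eqref{chart} has coarse space $X^G$.
\end{proof}

\begin{ex}\label{sharp}
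The bound is attained for every $K$ and every $n\geq1$. The companion matrix of $t^{p^n}-(1+\pi)$ is invertible over $\OO$, and its $p^n$-th power is scalar. It defines an action of $G=\Z/p^n$ on $\mathbf P_\OO^{p^n-1}$. The fixed points over $\overline K$ are the eigenlines. They correspond to the roots of the Eisenstein polynomial $f(z)=(1+z)^{p^n}-(1+\pi)$. In the notation of Lemma \ref{discs},
\[ \phi\Bigl(\frac e{p-1}\Bigr)=\frac e{p-1}+\sum_{\zeta^{p^n}=1,\ \zeta\neq1}v(1-\zeta)=c . \]
Each disc of the locus $v(f)\geq c$ thus contains $p$ roots, and $\Gamma^{c-1}$ acts nontrivially on $H^0(X^G_{\overline K},\Q_\ell)$.
\end{ex}

\begin{rem}
Let $A$ be an abelian scheme over $\OO$ and let $G=\Z/p^n$. Let $X$ be the kernel of the sum map $A^{p^n}\to A$, on which $G$ permutes the factors cyclically. Then $X^G=A[p^n]$, and Corollary \ref{scheme} with $i=0$ is Fontaine's bound for $A[p^n]$ (\cite[Th\'eor\`eme A]{Fo}).
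\end{rem}

\section{Moduli of Galois covers}

\subsection{The Hurwitz space as a fixed locus}\label{moduli}

Let $g\geq0$ and $N_1,\dots,N_r\geq1$ be integers, and put $N=\sum N_l$. Assume $2g-2+N>0$. The stack
\[ \overline\X=[\,\overline{\mathcal M}_{g,N}/(\mathfrak S_{N_1}\times\dots\times\mathfrak S_{N_r})\,] \]
is smooth and proper over $\Z$, and the singular curves form a relative normal crossings divisor (\cite{DM}, \cite{Kn}). The complement $\X$ classifies smooth curves $C$ of genus $g$ with disjoint \'etale divisors $D_1,\dots,D_r$ of degrees $N_1,\dots,N_r$. Thus $\X^{(G)}$ classifies these objects together with an action of $G$ on $C$ that preserves each $D_l$.

In characteristic $0$, let $C\to B$ be a connected $G$-cover of a curve of genus $h$, unramified outside distinct points $b_1,\dots,b_r$. Let $D_l$ be the reduced fibre over $b_l$. The Riemann--Hurwitz formula reads
\begin{equation}\label{RH}
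2g-2+N=|G|(2h-2+r)>0 .
\end{equation}
So the cover defines a point of $\X^{(G)}$, for one of finitely many values of $(g,N_1,\dots,N_r)$.

The points obtained in this way are those at which $G$ acts transitively on each $D_l$ and freely outside their union. In a family over a $\Q$-scheme, the fixed scheme of each element of $G$ is smooth and proper over the base, so these conditions are open and closed. The Hurwitz stack is the disjoint union of the resulting substacks of the $\X^{(G)}_\Q$, over the solutions of \eqref{RH} (compare \cite{BR}). Its coarse moduli space is $\Hur_{G,h,r}$. We record the consequence.

\begin{lem}\label{openclosed}
The scheme $\Hur_{G,h,r}$ is a finite disjoint union of open and closed subschemes of the coarse spaces of stacks $\X^{(G)}_\Q$, with $\X$ as above.
\end{lem}

\subsection{Lifting of group actions}

Before turning to cohomology, we apply Theorem \ref{fixed} directly to these stacks. Cornelissen \cite{Co} raised the question of a critical precision beyond which liftability of a curve with automorphisms implies liftability to characteristic $0$. For lifts over quotients of discrete valuation rings, we obtain such a precision in terms of the inertia groups alone. We make no assertion about lifts over other Artin rings.

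\begin{prop}
Let $G$ act faithfully on a smooth projective connected curve $C$ over $k$. Suppose that $(C,G)$ lifts to $\OO/a\OO$, where $a\neq0$ and
\[ v(a)>\max_{x\in C(k)}v(|G_x|)+\frac e{p-1}. \]
Then $(C,G)$ lifts to $\OO$.
\end{prop}

\begin{proof}
Suppose first that $v(a)>c$. Choose three free orbits in $C(k)$, lift one point of each to a section of the given lift, and take the translates of these sections. This gives a point of $\X^{(G)}(\OO/a\OO)$, with $r=3$ and $N_l=|G|$. In a chart \eqref{chart} it comes from a point of $U^G(\OO/a\OO)$, since $\OO/a\OO$ is strictly henselian. Lift that point to $U(\OO)$ and apply Theorem \ref{fixed} with $R=\OO$ and $R'=0$. We obtain a point of $U^G(\OO)$ with the same reduction modulo $\pi$, and hence a lift of $(C,G)$.

In general we use the local-global principle of Bertin and M\'ezard \cite[\S3.3]{BM}. It states that the morphism from the deformation functor of $(C,G)$ to the product of the deformation functors of the local actions, at one point of each wildly ramified orbit, is smooth. For such a point $x$, let $C_x\to\mathbf P^1_k$ be the Harbater--Katz--Gabber cover (\cite[1.4.1]{Ka}). This is a $G_x$-cover that is totally ramified over $\infty$, with the same local action as at $x$, and at most tamely ramified elsewhere.

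The local action at $x$ lifts to $\OO/a\OO$. By the principle, so does $(C_x,G_x)$. By the first case, $(C_x,G_x)$ lifts to $\OO$, and therefore so does the local action. The principle now gives a formal lift of $(C,G)$ over $\OO$, which is algebraic by Grothendieck's existence theorem.
\end{proof}

\subsection{Ramification of the cohomology and conclusion}

Take for $K$ the completion of the maximal unramified extension of $\Q_p$, so that $e=1$. For $u>0$, the group $\Gamma^u$ is the $u$-th upper ramification group of $\Gal(\overline\Q/\Q)$ at a place above $p$. Coarse moduli spaces commute with flat base change. Theorem \ref{main} and Lemma \ref{openclosed} therefore give our main result.

\begin{thm}\label{hurwitz}
Let $G$ be a finite group and $p$ a prime with $n=v_p(|G|)\geq1$. Let $2h-2+r>0$ and $\ell\neq p$. The upper ramification groups above $p$ of index
\[ u>n-1+\frac1{p-1} \]
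act trivially on $H^i(\Hur_{G,h,r}\otimes\overline\Q,\Q_\ell)$ and on $H^i_c(\Hur_{G,h,r}\otimes\overline\Q,\Q_\ell)$ for all $i$. In particular, for odd $p$ the $n$-th upper ramification groups act trivially.
\end{thm}

The same bound holds if the branch points are unordered, or if the identification of the Galois group with $G$ is forgotten, because these spaces are quotients of $\Hur_{G,h,r}$ by finite groups.

For $G=\Z/p^n$ with $p^n>2$, the three-point $G$-cover with branch cycles $(1,1,-2)$ has field of moduli $\Q(\zeta_{p^n})$, whose last upper break at $p$ is $n-1$. The optimal constant for Hurwitz spaces thus lies between $n-1$ and $n-1+1/(p-1)$. We do not know its exact value.

\begin{cor}
The exponent of the Artin conductor of $V=H^i(\Hur_{G,h,r}\otimes\overline\Q,\Q_\ell)$ at $p$ is at most $\bigl(n+\frac1{p-1}\bigr)\dim V$.
\end{cor}

\begin{proof}
The tame part is at most $\dim V$. The Swan conductor is the sum of the $\dim V$ breaks of $V$, each of which is at most $n-1+1/(p-1)$.
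\end{proof}

\begin{cor}
Let $G\neq1$, and let $F$ be the Galois extension of $\Q$ generated by the fields of definition of the geometric components of $\Hur_{G,h,r}$. The root discriminant of $F$ is less than
\[ |G|\prod_{p\,\mid\,|G|}p^{1/(p-1)} . \]
\end{cor}

\begin{proof}
The field $F$ is cut out by the action on $H^0$, and it is unramified at the primes not dividing $|G|$. At any other prime $p$, let $I^u$ be its upper ramification groups. The different has $p$-adic valuation $\int_{-1}^\infty(1-|I^u|^{-1})\,du$ (\cite[IV]{Se}). The integrand is less than $1$, and it vanishes for $u>n-1+1/(p-1)$.
\end{proof}

When $(h,r)=(0,3)$ the components are the covers themselves. For odd $p$ we then recover the bound of \cite{Ob1} and \cite{Ob2} on fields of moduli, with no hypothesis on $G$. For $n=1$, the tameness theorem of \cite{We} is stronger than ours in this case.

Finally, let $(h,r)$ be $(0,4)$ or $(1,1)$, so that $\Hur_{G,h,r}$ is a smooth curve. For $(1,1)$ its components are the modular curves with $G$-level structure, which are in general not of congruence type (\cite{Ch}).

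\begin{cor}
For $(h,r)=(0,4)$ or $(1,1)$, the smooth completion of $\Hur_{G,h,r}$ acquires semistable reduction over a finite Galois extension of $K$ whose upper ramification breaks are at most $n-1+1/(p-1)$.
\end{cor}

\begin{proof}
Let $J$ be the Jacobian of the completion, and take an odd prime $\ell\neq p$. The group $H^1$ of the completion injects into that of $\Hur_{G,h,r}$. By Theorem \ref{hurwitz}, the groups $\Gamma^u$ with $u>n-1+1/(p-1)$ fix the geometric components and act trivially on the Tate module of $J$, hence on $J[\ell]$. Over the field of definition of the components and of the points of $J[\ell]$, the Jacobian is semistable by Raynaud's criterion (\cite[IX, 4.7]{SGA7}). So is each component of the curve (\cite[Thm.~2.4]{DM} in genus at least $2$). A component of genus at most $1$ has semistable reduction as soon as it also has a rational point. The cusps provide such points: the exact sequence for $H^*_c$ and Theorem \ref{hurwitz} show that the same pro-$p$ groups $\Gamma^u$ fix the cusps, so we may adjoin their fields of definition.
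\end{proof}

\end{document}
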